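\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,a4wide,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{assumptions}[theorem]{Assumptions}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\N}{\mathcal N}
\newcommand{\B}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\e}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}

\begin{document}

\begin{center}
{\Large\bf On Poisson statistics for the low-energy spectrum of interacting bosons in random potentials in $d$ dimensions}
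\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study hard-core bosons with a nearest-neighbour interaction in a random potential on $\mathbb Z^d$, at positive density. Under a ``localization condition'' we prove that the spectrum above the ground state, magnified by the volume, converges to that of free fermions whose levels form a Poisson process. The intensity of this process is the compressibility. In particular, the rescaled spectral gap is asymptotically exponentially distributed. We verify the condition in every dimension when the hopping is weak. The main new ingredient is a Minami-type estimate for the many-body system, which we derive from the theory of stable polynomials.
\end{abstract}

\section{Introduction}

At zero temperature, repulsive bosons in a strong random potential are expected to form a \emph{Bose glass}, an insulator which is nevertheless compressible and gapless. Fisher, Weichman, Grinstein and Fisher \cite{FWGF} described its low-lying excitations as localized quasi-particles and quasi-holes, with a density of states that stays constant down to zero energy. If these excitations are independent, their energies in a volume $V$ should form a Poisson process on the scale $1/V$, and the spectral gap should be exponentially distributed on that scale. The corresponding dynamical exponent $z=d$ and the distribution of the gap have been investigated numerically in \cite{KR,CBTF}.

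For a single particle, Poisson statistics in the localized regime is due to Molchanov \cite{Mol} and Minami \cite{Min}. This also covers hard-core bosons on a chain without further interaction, which are free fermions after a Jordan--Wigner transformation; see \cite{KP} for their ground state. For interacting systems, localization has been proved for a fixed number of particles \cite{CS,AW}, for the XXZ chain in its Ising phase at bounded energies above the empty ground state \cite{BW,EKS,EK}, and for the ground state of quasi-periodic fermion chains \cite{Mas}. Imbrie's analysis of a disordered spin chain \cite{Imb} takes a bound on small level spacings as a hypothesis. We know of no earlier derivation of the low-energy level statistics of an interacting quantum gas at positive density in dimension $d\ge2$.

In this paper we confirm the picture above for hard-core bosons with weak hopping, in all dimensions $d\in\mathbb N$. We show that the energies $\mu_N$ needed to add the $N$th particle converge, near the chemical potential $\mu$ and on the scale $1/V$, to a Poisson process. We also show that \emph{all} low-lying eigenvalues, in every particle-number sector, are asymptotically sums of the numbers $|\mu_N-\mu|$, each used at most once. As a consequence,
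\[
\lim_{V\to\infty}\PP\big(V\cdot\gap>t\big)=\e^{-2\kappa t},\qquad t\ge0,
\]
where $\kappa>0$ is the compressibility. The hopping is small but independent of the volume.

Localization alone does not give such a result. One has to exclude that a single region of the sample carries several low-lying levels. Minami does so by using that the potential at one site is a perturbation of rank one, which fails for a many-body operator. We use instead that the ground states of the gas are stable polynomials. A degeneracy of three consecutive particle numbers then produces a polynomial with a double real zero which stays real-rooted under many perturbations. We show that this is incompatible with the interaction (Lemma~\ref{lem:repulsion}).

Section~\ref{sec:general} contains the model, the localization condition and the main results, Theorem~\ref{thm:main} and Corollary~\ref{cor:gap}. In Section~\ref{sec:example} we verify the condition at weak hopping (Theorem~\ref{thm:weak}). Appendix~\ref{sec:app} contains the estimates which hold for every value of the hopping.

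Finally, we indicate which ideas are borrowed. Stable polynomials were applied to exclusion dynamics in \cite{BBL}, and their use for XXZ models is a form of the Lee--Yang theorem of Suzuki and Fisher \cite{SF}. The field-induced gap in the proof of Lemma~\ref{lem:sector} is due to Rayudu and Takahashi \cite{RT} and to Bravyi, Gosset, Liu and Wong \cite{BGLW}; we include a short proof in the manner of Penrose and Lebowitz \cite{PL}. The passage from a spacing bound to a Minami-type bound, by shifting the whole potential, follows Dietlein and Elgart \cite{DE}. Section~\ref{sec:example} combines the multi-scale scheme of \cite{FS,vDK} with local Schrieffer--Wolff rotations as in \cite{BDL,Imb}.

\section{General model and results}\label{sec:general}

A \emph{box} $\Lambda\subset\mathbb Z^d$ is a product of finite intervals, and $V:=|\Lambda|$. Distances are taken in the maximum norm. For $X\subset\Lambda$ we write $X^t$ for the set of sites of $\Lambda$ within distance $t$ of $X$. The Hilbert space $\bigotimes_{x\in\Lambda}\mathbb C^2$ has the orthonormal basis $|S\rangle$, where $S\subset\Lambda$ is the set of occupied sites. Let $a_x$ annihilate the particle at $x$, and let $n_x:=a_x^*a_x$ and $\N:=\sum_xn_x$. We consider
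\begin{equation}
H_\Lambda:=\sum_{\langle xy\rangle\subset\Lambda}h_{xy}+\sum_{x\in\Lambda}\omega_xn_x,\qquad
h_{xy}:=-\lambda(a_x^*a_y+a_y^*a_x)+2\lambda\Delta\,n_xn_y,
\end{equation}
where the first sum runs over nearest-neighbour edges. In spin language, this is the easy-plane XXZ model in a random field. For a Hermitian matrix $K$, $\min K$ is its lowest eigenvalue and $\gap K$ is the difference of its two lowest eigenvalues, counted with multiplicity.

\begin{assumptions}\label{ass}\
\begin{enumerate}[(i)]
\item $0<\lambda\le1$ and $-1<\Delta<1$.
\item The $\omega_x$ are independent with a common density $g$, which is Lipschitz continuous on $[-1,1]$ and vanishes elsewhere.
\item The chemical potential $\mu$ is an interior point of a compact interval $J\subset[-8d,8d]$ whose distance to every discontinuity of $g$ exceeds $16d\lambda$.
\end{enumerate}
\end{assumptions}

By the Perron--Frobenius theorem, the lowest eigenvalue $\mathcal E(N)$ of $H_\Lambda$ in the sector $\N=N$ is simple and has a positive normalized eigenvector $\psi_N$. The \emph{addition energies} of $\Lambda$ are
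\[
\mu_N:=\mathcal E(N)-\mathcal E(N-1),\qquad 1\le N\le V .
\]
They satisfy $-7d\le\mu_1\le\dots\le\mu_V\le7d$ by Lemma~\ref{lem:convex}. By Lemma~\ref{lem:density}, for every interval $I$,
\begin{equation}\label{wegner}
\PP(\text{some }\mu_N\text{ lies in }I)\le CV^2|I| .
\end{equation}
Hence, for fixed $E$, the ground state of $H_\Lambda-E\N$ is almost surely unique and equals $\psi_N$ with $N=|\{j:\mu_j<E\}|$. We denote expectations in it by $\langle\cdot\rangle_{\Lambda,E}$.

The localization condition will say that, after a local change of basis, low-energy states agree with one fixed configuration outside a sparse set. A \emph{circuit of range $r$} is a product $U=U_1\cdots U_m$, where $U_i$ is a tensor product of number-conserving unitaries (gates) on disjoint sets of diameter at most $r_i$, and $\sum_i r_i\le r$. A \emph{frame of scale $\ell\ge4$} consists of a circuit $U$ of range $\ell/4$ and a basis vector $\sigma$. Given a frame and $|E|\le9d$, we put
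\[
K:=U^*(H_\Lambda-E\N)U .
\]
This is a sum of \emph{terms} $U^*h_{xy}U$ and $U^*(\omega_x-E)n_xU$. Each has norm at most $C(d)$ and a support of diameter at most $\ell$.

Let $P_X$ project onto the configurations which agree with $\sigma$ on $X$, and let $Q_X:=1-P_X$ and $q_x:=Q_{\{x\}}$. Note that $Q_X\le\sum_{x\in X}q_x$. We need two restrictions of $K$.
\begin{itemize}
\item For $D\subset\Lambda$, $K_D$ is the compression of $K$ to the range of $P_{\Lambda\setminus D}$, regarded as an operator on the sites of $D$.
\item For a box $B\subset\Lambda$, $K^B:=U_B^*(H_B-E\N)U_B$, where $U_B$ is obtained by deleting the gates not contained in $B$. If $X^\ell\subset B$, the terms of $K^B$ and of $K$ which meet $X$ are the same.
\end{itemize}
For $R\subset\Lambda$ let $L_S:=|\sigma_R\rangle\langle S|$, where $S$ runs over the configurations on $R$ other than $\sigma_R$. Then $\sum_SL_S^*L_S=Q_R$. With $\re T:=(T+T^*)/2$, we define
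\begin{equation}\label{Gamma}
\Gamma_R=\Gamma_R(K):=\re(Q_RK)-\sum_SL_S^*KL_S .
\end{equation}
Roughly speaking, this is the energy gained by resetting $R$ to $\sigma$. It is linear in $K$. Constants and terms not meeting $R$ do not contribute to it, and its norm is at most twice that of the sum of the remaining terms. If $X$ contains $R$ and the supports of these terms, then
\begin{equation}\label{GammaP}
P_X\Gamma_RP_X=0,\qquad \|\Gamma_RP_X\|=\tfrac12\|Q_RK\sigma\| .
\end{equation}

\begin{definition}\label{def:good}
A site $x$ is \emph{$(\delta,M)$-good} in a frame of scale $\ell$ if
\begin{equation}\label{good}
\|q_xK\sigma\|\le\delta\qquad\text{and}\qquad q_x\le\delta+\sum_{R\subset\{x\}^\ell}c_R\Gamma_R
\end{equation}
for some $c_R\ge0$ with $\sum_Rc_R\le M$.

The \emph{localization condition} holds if there are an integer $A\ge2$ and $\eps_0\in(0,1)$ with the following property. Put $\ell_k:=4A^k$ and $\eps_k:=\eps_0^{(3/2)^k}$. For every box $\Lambda$, every $|E|\le8d$ and every $k\ge0$ there is a random set $\B=\B_k(\Lambda,E)\subset\Lambda$ such that:
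\begin{enumerate}[(a)]
\item the event $x\in\B$ depends only on the potential in $\{x\}^{\ell_k}$ and has probability at most $\eps_k$;
\item for every chemical potential $E'$ with $|E'-E|\le\eps_k^{3/2}$ there is a frame of scale $\ell_k$ in which all $x\notin\B$ are $(\eps_k^{1000},\eps_k^{-10})$-good.
\end{enumerate}
\end{definition}

We first record two deterministic consequences of \eqref{good}.

\begin{lemma}\label{lem:basic}
\begin{enumerate}[(a)]
\item Let $x$ be $(\delta,M)$-good. Let $\tilde K$ be $K$, or $K_D$ for any $D$, or $K^B$ with $B\supset\{x\}^{2\ell}$. Then every vector $f$ on which $\tilde K$ acts satisfies
\begin{equation}\label{star}
\|q_xf\|^2\le\delta\|f\|^2+M\max_{R\subset\{x\}^\ell}\big|\langle Q_Rf,(\tilde K-\min\tilde K)f\rangle\big| .
\end{equation}
\item Let all sites of $Y:=D^\ell\setminus D$ be $(\delta,M)$-good, let $|Y|\delta\le1/2$, and let $B\supset D^{3\ell}$ be a box. If $K_D$ has $n$ eigenvalues at most $\min K_D+e$, then $H_B-E\N$ has $n$ eigenvalues within $e+C(d)\ell^d|Y|^{3/2}\delta^{1/2}$ of its lowest one, with the same differences of particle numbers.
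\end{enumerate}
\end{lemma}
\begin{proof}
(a) The operators $L_S$ and $Q_R$ preserve the space on which $\tilde K$ acts. So we may replace $K$ by $\tilde K-\min\tilde K\ge0$ in $\langle f,\Gamma_Rf\rangle$ and then drop the sum in \eqref{Gamma}.

(b) Let $\Psi$ be a normalized ground state of $K^B$. By (a), $\|Q_Y\Psi\|^2\le|Y|\delta$. Hence
\[
\langle P_Y\Psi,(K^B-\min K^B)P_Y\Psi\rangle=\langle Q_Y\Psi,[K^B,Q_Y]\Psi\rangle\le C\ell^d|Y|^{3/2}\delta^{1/2}.
\]
No term meets both $D$ and $B\setminus D^\ell$. The compression of $K^B$ to the range of $P_Y$ therefore has the form $K_D\otimes1+1\otimes K'$, with $K'$ number-conserving. Its lowest eigenvalue exceeds $\min K^B$ by at most twice the bound above. Now apply the min--max principle in each sector to the products of eigenvectors of $K_D$ with a ground state of $K'$.
\end{proof}

For the rest of this section we assume Assumptions~\ref{ass} and the localization condition. Suppose that $\{x\}^{3\ell_k}\subset B\subset\Lambda$ and $E\in J$. Then, with probability at least $1-C\ell_k^d\eps_k$,
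\begin{equation}\label{local}
\big|\langle n_x\rangle_{\Lambda,E}-\langle n_x\rangle_{B,E}\big|\le C\ell_k^d\eps_k .
\end{equation}
Indeed, with this probability $X:=\{x\}^{\ell_k}$ does not meet $\B$. The operator $U^*n_xU=U_B^*n_xU_B$ is supported in $X$, and by \eqref{star} the ground states of $K$ and of $K^B$ satisfy $\|Q_X\Psi\|^2\le|X|\eps_k^{1000}$. So both expectations are close to $\langle\sigma,U^*n_xU\sigma\rangle$.

\begin{prop}[Compressibility]\label{prop:kappa}
There is a continuous function $\kappa$ on $J$ such that
\[
\frac1V\frac{d}{dE}\E\langle\N\rangle_{\Lambda,E}\longrightarrow\kappa(E)
\]
uniformly on $J$ as the shortest side of $\Lambda$ tends to infinity.
\end{prop}
\begin{proof}
Put $f_{x,\Lambda}(E):=\E\langle n_x\rangle_{\Lambda,E}$ and $p_N(x):=\langle\psi_N,n_x\psi_N\rangle-\langle\psi_{N-1},n_x\psi_{N-1}\rangle$. Then $f_{x,\Lambda}(E)=\sum_N\E[p_N(x)1_{\mu_N<E}]$. By Lemma~\ref{lem:density}, $f'_{x,\Lambda}$ is bounded by $CV^2$ and is Lipschitz on $J$ with constant $CV^3$.

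Let $B_k:=\{x\}^{3\ell_k}$. By \eqref{local}, $|f_{x,B_{k+1}}-f_{x,B_k}|\le C\ell_k^d\eps_k$ on $J$. Interpolating between this bound and the Lipschitz bound gives
\begin{equation}\label{telescope}
\sup_J|f'_{x,B_{k+1}}-f'_{x,B_k}|\le C\ell_k^{2d}\eps_k^{1/2},\qquad C=C(d,g,J,A).
\end{equation}
The right-hand side is summable. Applied to the cubes $[-3\ell_k,3\ell_k]^d$ with $x=0$, this defines a uniform limit $\kappa$. For general $\Lambda$ we have $B_k=\Lambda$ for large $k$. So $f'_{x,\Lambda}$ is bounded uniformly in $x$ and $\Lambda$, and it tends to $\kappa$ uniformly on $J$ as the distance from $x$ to $\mathbb Z^d\setminus\Lambda$ grows. Averaging over $x$ proves the claim.
\end{proof}

Since $\langle\N\rangle_{\Lambda,E}$ counts the addition energies below $E$, the derivative in Proposition~\ref{prop:kappa} is also their intensity. The next result replaces Minami's estimate.

\begin{prop}[Minami-type estimate]\label{prop:minami}
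For every $p>0$ there is $c>0$ such that, for all small $\eta$, all boxes with $V\le(\ln\frac1\eta)^p$ and all intervals $I\subset J$ of length $\eta$,
\[
\PP(\text{at least two addition energies lie in }I)\le\eta\exp\big(-(\ln\tfrac1\eta)^c\big).
\]
\end{prop}
\begin{proof}
Let $\mathcal A$ be the event that $\mu_{N+1}-\mu_N\le\eta$ for some $N$. It is invariant under adding a constant to the potential. By Lemma~\ref{lem:density}, the probability in question is at most $CV^2\eta\,\PP(\mathcal A)^{1/2}$.

Let $k$ be maximal with $\ell_k^{2d+1}\le\ln\frac1\eta$, and write $\ell=\ell_k$, $\eps=\eps_k$. Then $V\le\ell^C$ and $\e^{-C\ell}\le\eps\le\exp(-(\ln\frac1\eta)^{c'})$ for some $c'>0$. It thus suffices to prove $\PP(\mathcal A)\le CV^2\eps^{1/2}$.

Let $E$ run through a grid of mesh $\eps^{3/2}$ in $[-8d,8d]$. By independence, the probability that one of the sets $\B_k(\Lambda,E)$ contains two points more than $2\ell$ apart is at most $CV^2\eps^{2}\eps^{-3/2}$. Suppose that this does not happen, and fix $N<V$. Take the grid point $E$ nearest to $\mu_N$, its set $\B$, and the frame for $E'=\mu_N$. Then $\B^\ell$ lies in a box $R\subset\Lambda$ with $2\le|R|\le(4\ell+1)^d$.

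Let $f$ be a unit vector in the spectral subspace of $K-\min K$ for $[0,\eps^{11}]$. By \eqref{star}, $\|Q_{\Lambda\setminus\B}f\|^2\le2V\eps$. If $T$ is supported outside $R$ and $\|T\|\le1$, then $U^*TU$ is supported outside $\B$. Hence
\[
|\langle Uf,TUf\rangle-\langle U\sigma,TU\sigma\rangle|\le C(V\eps)^{1/2}\le\frac1{10V}.
\]
Lemma~\ref{lem:repulsion} with $e_0=\eps^{11}$ now gives $\mu_{N+1}-\mu_N\ge\exp(-C\ell^{2d}\ln\ell)>\eta$. So $\mathcal A$ does not occur.
\end{proof}

We come to the main result. Let $\Lambda=\{1,\dots,L\}^d$, and let $N_0$ be the particle number of the ground state of $H_\Lambda-\mu\N$. For $q\in\mathbb Z$ and $j\in\mathbb N$, let $E_L^{q,j}$ be the $j$th eigenvalue of $H_\Lambda-\mu\N-\min(H_\Lambda-\mu\N)$ in the sector $\N=N_0+q$. For a point configuration $\xi$ in $\mathbb R\setminus\{0\}$, let $e^{q,j}(\xi)$ be the $j$th smallest of the numbers
\[
\sum_{t\in F}|t|,\qquad F\subset\xi\ \text{finite},\quad\sum_{t\in F}\sgn t=q .
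\]
These are the excitation energies of free fermions with one-particle levels $\xi$ and Fermi energy zero.

\begin{theorem}[Poisson statistics]\label{thm:main}
Suppose that Assumptions~\ref{ass} and the localization condition hold, and that $\kappa:=\kappa(\mu)>0$. Let $\xi$ be a Poisson process on $\mathbb R$ of intensity $\kappa$. Then, as $L\to\infty$:
\begin{enumerate}[(a)]
\item the point process $\xi_L:=\sum_N\delta_{V(\mu_N-\mu)}$ converges in distribution to $\xi$;
\item $VE_L^{q,j}-e^{q,j}(\xi_L)\to0$ in probability for all $q$ and $j$. In particular, the variables $VE_L^{q,j}$ converge jointly in distribution to the variables $e^{q,j}(\xi)$.
\end{enumerate}
\end{theorem}
\begin{proof}
We say that an event is \emph{likely} if its probability tends to one.

(a) Let $k$ be minimal with $\eps_k\le V^{-3}$, and let $\ell=\ell_k$. Then $\ell\to\infty$ and $\ell\le(\ln V)^C$. Partition $\Lambda$ into boxes $B$ with sides between $\ell^{2d+2}$ and $2\ell^{2d+2}$, and let $B(x)$ be the box containing $x$. Fix $s<t$ and put $I:=[\mu+s/V,\mu+t/V]$. By \eqref{local} it is likely that, for all $x$ and both endpoints $E$ of $I$,
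\[
\langle n_x\rangle_{\Lambda,E}=\langle n_x\rangle_{\{x\}^{3\ell},E}+O(V^{-2}),\qquad
\langle n_x\rangle_{B(x),E}=\langle n_x\rangle_{B(x)\cap\{x\}^{3\ell},E}+O(V^{-2}).
\]
The two small boxes on the right coincide except for $O(V\ell^{-2d-1})$ sites $x$. By \eqref{wegner}, the probability that one of these exceptional boxes has an addition energy in $I$ is $O(V\ell^{-2d-1}\ell^{2d}/V)$, which tends to zero. If none has, their ground states are the same at both endpoints of $I$.

We now subtract the values at the two endpoints and sum over $x$. This shows that the number of addition energies of $\Lambda$ in $I$, and the total number of addition energies of the boxes $B$ in $I$, differ by $O(V^{-1})$. Being integers, they are equal on a likely event.

The boxes $B$ are independent, and by \eqref{wegner} each contributes with a probability that tends to zero uniformly. Their expected total contribution tends to $\kappa(t-s)$ by Proposition~\ref{prop:kappa}. By Proposition~\ref{prop:minami}, the expected contribution of the boxes with two or more addition energies in $I$ is at most $V|I|\exp(-(\ln\frac1{|I|})^c)$, which tends to zero. The limit theorem for superpositions of independent point processes \cite[Section 11.2]{DV} now yields (a).

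(b) This time let $k$ be minimal with $\eps_k\le V^{-1/40}$, let $\ell=\ell_k\le(\ln V)^C$, and take the set $\B$ and the frame for $E=E'=\mu$. The sites outside $\B$ are $(V^{-25},V^{3/8})$-good. Put $e:=V^{-1}\ln V$ and $D:=\B^{50\ell}$.

First we reduce $K$ to $K_D$. Let $f$ be a normalized eigenvector of $K$ with eigenvalue at most $\min K+e$. For $x\notin\B$ and large $L$, \eqref{star} gives
\[
\|q_xf\|^2\le V^{-25}+V^{-1/2}\max_{y\in\{x\}^\ell}\|q_yf\|^2 .
\]
After $50$ iterations we have $\|q_xf\|^2\le3V^{-25}$ for $x\notin D$, and so $\|Q_{\Lambda\setminus D}f\|\le2V^{-12}$. Since $\|K\|\le CV$, the min--max principle gives the following for $j\le V$.
\begin{quote}
$(*)$ In each sector, the $j$th eigenvalue of $K_D$ is at least the $j$th eigenvalue of $K$. If the latter is at most $\min K+e$, the two differ by at most $V^{-10}$.
\end{quote}

Next we describe $K_D$. Split $\B$ into classes $Z$ by linking points at distance at most $200\ell$. If the constant $C'$ is large enough, a class of diameter greater than $C'\ell$ contains $100$ points with mutual distances between $2\ell+1$ and $C'\ell$. The probability that $\B$ contains such points is at most $V(C\ell^d\eps_k)^{100}$, which tends to zero. So it is likely that all classes have diameter at most $C'\ell$. No term meets two of the sets $Z^{50\ell}$. Up to a constant, $K_D$ is therefore the sum of the operators $k_Z:=K_{Z^{50\ell}}$, which act on disjoint sets of sites.

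By Proposition~\ref{prop:minami} and a union bound, it is likely that no box $B=\{x\}^{(C'+53)\ell}$ has two addition energies within $30|B|^2e$ of $\mu$. Lemmas~\ref{lem:sector}(b) and \ref{lem:basic}(b) then show that each $k_Z$ has at most two eigenvalues in $[\min k_Z,\min k_Z+e]$. If it has two, their particle numbers differ by one. In that case let $t_Z$ be their difference, taken with a plus sign if the higher one has more particles and with a minus sign otherwise.

Fix $q$ and $j$, and put $n:=|q|+2j$. By (a), it is likely that no addition energy of $\Lambda$ is within $V^{-2}$ of $\mu$, and that the $n$ nearest ones on each side are within $e/(10n)$ of $\mu$. By $(*)$, every ground state of $K_D$ then has $N_0$ particles, and all $t_Z$ are nonzero. The eigenvalues of $K_D-\min K_D$ in $[0,e]$ are exactly the sums $\sum_{Z\in F}|t_Z|$ which do not exceed $e$. The corresponding particle number is $N_0+\sum_{Z\in F}\sgn t_Z$.

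For $1\le i\le n$ we have $E_L^{i,1}=\sum_{m=1}^i(\mu_{N_0+m}-\mu)\le e/10$. By $(*)$, this equals the sum of the $i$ smallest positive $t_Z$ up to $O(V^{-10})$. The same argument applies to $E_L^{-i,1}$. Hence the $n$ numbers $t_Z$ nearest to zero on each side agree with the corresponding numbers $\mu_N-\mu$ up to $O(V^{-10})$. The quantity $e^{q,j}$ depends only on these $2n$ numbers, is a Lipschitz function of them, and is at most $e/2$. A last application of $(*)$ gives $VE_L^{q,j}=e^{q,j}(\xi_L)+O(V^{-9})$. The joint convergence follows from (a) and the continuous mapping theorem.
\end{proof}

\begin{cor}[Law of the spectral gap]\label{cor:gap}
Under the hypotheses of Theorem~\ref{thm:main}, for all $t\ge0$,
\[
\lim_{L\to\infty}\PP\big(V\gap(H_\Lambda-\mu\N)>t\big)=\e^{-2\kappa t},\qquad
\lim_{L\to\infty}\PP\big(VE_L^{0,2}>t\big)=(1+\kappa t)\e^{-\kappa t}.
\]
\end{cor}
\begin{proof}
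Since the addition energies are ordered, the gap is $\min\{E_L^{1,1},E_L^{-1,1},E_L^{0,2}\}$. The variables $e^{1,1}(\xi)$ and $e^{-1,1}(\xi)$ are independent and exponential with rate $\kappa$, and $e^{0,2}(\xi)$ is their sum.
\end{proof}

\begin{remark}
The endpoints $\Delta=\pm1$ are not covered, since the proof of Lemma~\ref{lem:repulsion} needs $|\Delta|<1$. For instance, two sites with equal potentials and $\Delta=-1$ have $\mu_1=\mu_2$. We also make no claim about the localization condition beyond the regime of the next section.
\end{remark}

\section{An example: the gas at weak hopping}\label{sec:example}

In this section we show that all hypotheses of Theorem~\ref{thm:main} are met when $\lambda$ is small. This includes the uniform distribution on $[-1,1]$.

\begin{theorem}[Localization condition at weak hopping]\label{thm:weak}
Let $d\in\mathbb N$, let $g$ be as in Assumptions~\ref{ass}(ii), and let $\mu\in(-1,1)$ with $g(\mu)>0$. There is $\lambda_0=\lambda_0(d,g,\mu)>0$ such that, for $0<\lambda\le\lambda_0$ and $|\Delta|<1$, Assumptions~\ref{ass} and the localization condition hold and $\kappa(\mu)>0$. Moreover, $\kappa(\mu)\to g(\mu)$ as $\lambda\to0$.
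\end{theorem}

The proof alternates between two operations on frames. The first removes an isolated group of bad sites and loses accuracy. The second restores the accuracy. In both lemmas the constants $C,C_1,C_2,C_3$ depend only on $d$, and $M\ge1$.

\begin{lemma}\label{lem:absorb}
Consider a frame of scale $\ell$ and sites $z$ at mutual distances greater than $20\ell$. Suppose that, for each $z$, all sites of $\{z\}^{5\ell}\setminus\{z\}^{2\ell}$ are $(\delta,M)$-good and $\gap(H_{\{z\}^{7\ell}}-E\N)\ge\gamma$. Suppose also that $\delta^{1/4}\le\gamma\le1$ and $\delta\le(C_1\ell)^{-C_1}$. Then there is a frame of scale $20\ell$ in which all previously $(\delta,M)$-good sites, and all sites of the sets $\{z\}^{2\ell}$, are $(C\ell^C\delta^{1/2}/\gamma,\ C\ell^CM/\gamma^2)$-good.
\end{lemma}
\begin{proof}
We write $\cO(t)$ for a quantity of norm at most $C\ell^Ct$. The constructions at different $z$ involve different terms, so we treat one $z$. Put $Z:=\{z\}^{2\ell}$, $D:=Z^{2\ell}$ and $Y:=D^\ell\setminus D$.

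By Lemma~\ref{lem:basic}(b), $\gap K_D\ge\gamma/2$. The ground state $\psi$ of $K_D$ thus has a definite particle number, and $\|Q_{D\setminus Z}\psi\|=\cO(\delta^{1/2})$ by \eqref{star}. Write the normalization of $P_{D\setminus Z}\psi$ as $\varphi\otimes\sigma_{D\setminus Z}$. Change $\sigma$ inside $Z$ so that $\sigma_Z$ has as many particles as $\varphi$, and choose a number-conserving unitary $W$ on $Z$ with $W\sigma_Z=\varphi$. The new frame is $(UW,\sigma)$. From now on $K$, $P_X$ and $\Gamma_R$ refer to it.

The first inequality in \eqref{good} is unaffected for $x\notin Z^\ell$, and the second is unaffected for $x\notin D$. Let $k:=K_D-\min K_D$, so that $\|k\|=\cO(1)$. The vector $\sigma$ is within $\cO(\delta^{1/2})$ of the ground state of $k$. Therefore
\[
k\sigma=\cO(\delta^{1/2}),\qquad k\ge\tfrac\gamma2Q_D-\cO(\delta^{1/2}).
\]
The terms meeting a site $x\in Z^\ell$ are supported in $D$, so $q_xK\sigma=q_xk\sigma=\cO(\delta^{1/2})$.

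It remains to prove the second inequality in \eqref{good} for $x\in D$. The terms meeting $D$ are supported in $D\cup Y$. Hence
\[
P_Y\Gamma_DP_Y=\big(\re(Q_Dk)-\langle\sigma,k\sigma\rangle Q_D\big)P_Y\ge\tfrac\gamma2Q_DP_Y-\cO(\delta^{1/2}).
\]
Moreover $\|\Gamma_D\|=\cO(1)$, and $\Gamma_DP_{D\cup Y}=\cO(\delta^{1/2})$ by \eqref{GammaP}. We decompose $1=P_{D\cup Y}+Q_DP_Y+Q_Y$ and apply the Cauchy--Schwarz inequality to the cross term between the last two projections. This gives
\[
\Gamma_D\ge\tfrac\gamma4Q_DP_Y-\cO(\gamma^{-1})Q_Y-\cO(\delta^{1/2}).
\]
Consequently, for $x\in D$,
\[
q_x\le Q_DP_Y+Q_Y\le\frac4\gamma\Gamma_D+\cO(\gamma^{-2})\sum_{y\in Y}q_y+\cO(\delta^{1/2}/\gamma).
\]
Inserting \eqref{good} for the sites $y\in Y$ finishes the proof.
\end{proof}

\begin{lemma}\label{lem:improve}
Suppose that, in a frame of scale $\ell$, all sites outside a set $\B$ are $(\delta,M)$-good, where $\delta\le(C_1\ell M)^{-C_1}$. Then there is a frame of scale $C_2\ell$ in which all sites outside $\B^{C_2\ell}$ are $(\delta^{4/3},2M)$-good.
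\end{lemma}
\begin{proof}
Now $\cO(t)$ denotes a quantity of norm at most $C(\ell M)^Ct$. Subtract a constant from $K$ so that $\langle\sigma,K\sigma\rangle=0$. Then $K\sigma$ is a linear combination of configurations which differ from $\sigma$ on a nonempty set of diameter at most $\ell$. Tile $\Lambda$ by its intersections $\Box$ with a grid of cubes of side $\ell$. Assign each such set to the tile containing its lexicographically first point. This gives $K\sigma=\sum_\Box f_\Box$, where $f_\Box$ agrees with $\sigma$ outside $\Box^\ell$.

Call $\Box$ \emph{active} if $D:=\Box^{4\ell}$ does not meet $\B$. For an active tile put $k:=K_D$ and $e:=\min k$. Then $f_\Box$ and $k\sigma$ are $\cO(\delta)$. Summing \eqref{star} over $x\in D$ gives, for unit vectors $f$,
\[
\|Q_Df\|^2\le|D|\delta+|D|M\|(k-e)f\| .
\]
For a ground state $\psi$ of $k$ this shows $|\langle\sigma,\psi\rangle|\ge1/2$. Since $e\langle\sigma,\psi\rangle=\langle k\sigma,\psi\rangle$, we get $e=\cO(\delta)$. For $f\perp\sigma$ the same inequality shows that $Q_Dk$ is invertible on $\sigma^\perp$, with inverse $\cO(1)$.

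Let $\varphi\perp\sigma$ solve $Q_Dk\varphi=f_\Box$. Then $\varphi=\cO(\delta)$, it has the same particle number as $\sigma$, and $k\varphi=f_\Box+\cO(\delta^2)\sigma$. If $y\in D\setminus\Box^{2\ell}$ and $R\subset\{y\}^\ell$, then $Q_Rk\varphi=0$. So \eqref{star} gives
\[
\|q_y\varphi\|^2\le(\delta+M|e|)\|\varphi\|^2=\cO(\delta^3).
\]
Thus $\tilde\varphi:=P_{D\setminus\Box^{2\ell}}\varphi$ equals $\varphi+\cO(\delta^{3/2})$. Define $G_\Box:=|\tilde\varphi\rangle\langle\sigma|-|\sigma\rangle\langle\tilde\varphi|$ as an operator on the sites of $\Box^{2\ell}$. The commutator $[G_\Box,K]$ is supported in $D$, and
\begin{equation}\label{homological}
[G_\Box,K]\sigma=G_\Box k\sigma-k\tilde\varphi=-f_\Box+\cO(\delta^{3/2}).
\end{equation}

Let $W$ be the product of the unitaries $\e^{-G_\Box}$ over the active tiles, arranged in $6^d$ layers of disjoint gates. The new frame is $(UW,\sigma)$, and we put $K':=W^*KW$. For each term $h$ of $K$ we have $W^*hW=h+\sum_\Box[G_\Box,h]+\cO(\delta^2)$, and all these operators are supported within distance $C\ell$ of $h$. So \eqref{homological} yields
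\begin{equation}\label{newdefect}
q_xK'\sigma=\cO(\delta^{3/2})\qquad\text{for }x\notin\B^{C\ell}.
\end{equation}

We also have $\Gamma_R(K')-\Gamma_R(K)=\cO(\delta)$ for all sets $R$ of diameter at most $2\ell$. Hence there is $\theta=\cO(\delta)$, with $\theta\ge\delta$, such that every $x\notin\B$ satisfies
\begin{equation}\label{Tx}
T_x:=\sum_Rc_R\Gamma_R(K')-q_x\ge-\theta ,
\end{equation}
with the old coefficients $c_R$. Let $X:=\{x\}^{C_3\ell}$ be large enough to contain all terms of $K'$ which meet $\{x\}^\ell$. Choose $C_2$ large, and let $x\notin\B^{C_2\ell}$. By \eqref{GammaP} and \eqref{newdefect}, $P_XT_xP_X=0$ and $T_xP_X=\cO(\delta^{3/2})$. Together with \eqref{Tx} and the Cauchy--Schwarz inequality, this gives $T_x\ge-2\theta Q_X-\cO(\delta^3/\theta)$. Therefore
\[
q_x\le\sum_Rc_R\Gamma_R(K')+2\theta\sum_{y\in X}q_y+\cO(\delta^2).
\]
We insert \eqref{Tx} for the sites $y\in X$. The constant term becomes $\cO(\delta^2)$, and the coefficients add up to at most $(1+2\theta|X|)M\le2M$. Finally, $\cO(\delta^{3/2})\le\delta^{4/3}$ if $C_1$ is large.
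\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weak}]
Fix a compact interval $J\subset(-1,1)$ with $\mu$ in its interior. Then Assumptions~\ref{ass} hold for small $\lambda$. We take $C_2\ge2$ to be an integer and put $A:=100C_2^5+21$. Let $b=b(d)\ge1000$ be large. Let $\eps_0$ be so small that each of the finitely many expressions $C\ell_k^C$ below is at most $\eps_k^{-1/10}$ for all $k$. Assume that $8d\lambda\le\eps_0^{b+2}$. We prove the localization condition by induction on $k$, with $\eps_k^b$ in place of $\eps_k^{1000}$.

For $k=0$ put $\B_0:=\{x:|\omega_x-E|<\eps_0^{5/4}\}$, which satisfies (a). Take $U=1$, and let $\sigma$ occupy the sites with $\omega_x<E'$. If $x\notin\B_0$, then $|\omega_x-E'|\ge\eps_0^2$. Moreover,
\[
\|q_xK\sigma\|\le4d\lambda,\qquad\Gamma_{\{x\}}\ge|\omega_x-E'|\,q_x-8d\lambda .
\]
So $x$ is $(\eps_0^b,\eps_0^{-2})$-good.

For the induction step write $\ell=\ell_k$ and $\eps=\eps_k$. Call $z\in\B_k$ \emph{removable} if
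\[
\B_k\cap\{z\}^{20\ell}\subset\{z\}^{2\ell}\qquad\text{and}\qquad\gap(H_{\{z\}^{7\ell}}-E\N)\ge2\eps^2 .
\]
Let $\B_{k+1}$ consist of the sites within distance $100C_2^5\ell$ of a point of $\B_k$ which is not removable. The event $x\in\B_{k+1}$ depends only on the potential in $\{x\}^{A\ell}$. By independence, the probability that $z\in\B_k$ and the first requirement fails is at most $C\ell^d\eps^2$. By Lemma~\ref{lem:sector}(b) and \eqref{wegner}, the second requirement fails with probability at most $C\ell^{4d}\eps^2$. Thus $\PP(x\in\B_{k+1})\le C\ell^{5d}\eps^2\le\eps^{3/2}$, which is (a).

Now let $|E'-E|\le\eps_{k+1}^{3/2}=\eps^{9/4}$. At the chemical potential $E'$, the gaps above are still at least $\gamma:=\eps^2$. Choose a maximal family of removable points at mutual distances greater than $2\ell$. These distances in fact exceed $20\ell$, and every removable point is within $2\ell$ of the family. Lemma~\ref{lem:absorb} gives a frame of scale $20\ell$ in which all sites other than the non-removable points of $\B_k$ are $(\eps^{2b/5},C\ell^C\eps^{-14})$-good.

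We then apply Lemma~\ref{lem:improve} five times, which is allowed if $b$ is large. Since $\frac25(\frac43)^5>\frac32$, we obtain a frame of scale $A\ell$ in which all sites outside $\B_{k+1}$ are $(\eps^{3b/2},\eps^{-15})$-good. This is (b) at level $k+1$.

It remains to study $\kappa$. The argument above allows us to let $\eps_0\to0$ as $\lambda\to0$, with $A$ fixed. By \eqref{telescope}, $\kappa-f'_{0,B_0}\to0$ uniformly on $J$, where $B_0=[-12,12]^d$. By \eqref{occupation} below, $f_{0,B_0}(E)\to\PP(\omega_0<E)$ uniformly on $J$. The derivatives $f'_{0,B_0}$ are Lipschitz on $J$ uniformly in $\lambda$, so they converge to $g$. Hence $\kappa(\mu)\to g(\mu)>0$.
\end{proof}

\appendix
\section{Miscellaneous results}\label{sec:app}

The results of this appendix do not use the localization condition.

A polynomial is \emph{stable} if it vanishes identically or has no zero with all variables in the open upper half-plane. We use the following standard facts \cite{Wag,COSW}.
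\begin{itemize}
\item Stability is preserved by products, derivatives, locally uniform limits, identification of variables, real translations, and setting a variable equal to a real number.
\item A real polynomial $c_0+c_1z+c_2w+c_3zw$ is stable if and only if $c_1c_2\ge c_0c_3$.
\item A quadratic form with nonnegative coefficients is stable if its matrix has at most one positive eigenvalue.
\end{itemize}
The first fact implies that stability is preserved by \emph{contraction}, that is, by applying $\partial_z+\partial_w$ and then setting $z=w=0$.

We identify a vector $f$ with the polynomial $\sum_Sf(S)z^S$, where $z^S=\prod_{x\in S}z_x$. Following \cite{BB}, we associate with an operator $T$ the \emph{symbol} $\sum_{S,S'}\langle S'|T|S\rangle z^{S'}w^{\Lambda\setminus S}$. We call $T$ \emph{admissible} if its symbol is stable. Composing operators, applying an operator to a vector, and taking a trace are all contractions. So is taking the scalar product with a real stable vector $f$, because $\sum_Sf(S)w^{\Lambda\setminus S}$ is then stable too. These operations therefore preserve stability, jointly in any additional variables.

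On a single site, every real matrix with nonnegative determinant is admissible. Moreover, the operators
\begin{equation}\label{onesite}
\e^{ua_x},\qquad 1+u(a_x-a_x^*),\qquad a_x^*+\alpha(1-n_x)+\alpha'n_x+\alpha\alpha'a_x
\end{equation}
have the symbols $z+w+u$, $\;z+w+u(1-zw)$ and $(z+\alpha)(w+\alpha')$. These are stable in all their variables. For the second, note that $(z+w)/(1-zw)$ has positive imaginary part whenever $z$ and $w$ do and $zw\ne1$.

\begin{lemma}\label{lem:convex}
For $|\Delta|\le1$ and $t\ge0$, the operators $\e^{-th_{xy}}$ and $\e^{-tH_\Lambda}$ are admissible. The vectors $\psi_N$ are stable, and $\mu_1\le\dots\le\mu_V$. If all $|\omega_x|\le1$, then all $|\mu_N|\le7d$.
\end{lemma}
\begin{proof}
Put $p:=\e^{-t\lambda\Delta}$. After a positive rescaling of the variables, the symbol of $\e^{-th_{xy}}$ is
\[
p(z_xz_y+w_xw_y)+\cosh(t\lambda)(z_xw_y+z_yw_x)+\sinh(t\lambda)(z_xw_x+z_yw_y).
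\]
Up to a factor $1/2$, its matrix has the eigenvalues $p\pm\e^{t\lambda}$ and $-p\pm\e^{-t\lambda}$. Only one of them is positive. The Trotter formula then gives the claim for $\e^{-tH_\Lambda}$.

The elementary symmetric polynomial $s_N$ is stable, and $\psi_N$ is the normalized limit of $\e^{-tH_\Lambda}s_N$ as $t\to\infty$. Next, identify all variables in $\e^{-tH_\Lambda}\prod_x(1+z_x)$. This gives a real-rooted polynomial with coefficients $c_N=\langle s_N,\e^{-tH_\Lambda}s_N\rangle$. Newton's inequality $c_N^2\ge c_{N-1}c_{N+1}$ and the limit $t^{-1}\ln c_N\to-\mathcal E(N)$ yield $\mu_N\le\mu_{N+1}$. Finally, the one-particle and one-hole sectors give $\mu_1\ge-1-2d\lambda$ and $\mu_V\le1+6d\lambda$.
\end{proof}

\begin{lemma}\label{lem:sector}
\begin{enumerate}[(a)]
\item For $1\le N<V$, the gap of $H_\Lambda$ within the sector $\N=N$ is at least $(\mu_{N+1}-\mu_N)/(4V^2)$.
\item If no addition energy lies in $[E-\eta,E+\eta]$, then $\gap(H_\Lambda-E\N)\ge\eta/(10V^2)$. If at most one lies there, then $H_\Lambda-E\N$ has at most two eigenvalues within $\eta/(10V^2)$ of its minimum. If there are two, their particle numbers differ by one.
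\end{enumerate}
\end{lemma}
\begin{proof}
(a) We may assume that $G:=\mu_{N+1}-\mu_N>0$. Let $K$ be $H_\Lambda-\frac12(\mu_N+\mu_{N+1})\N$, shifted so that $\min K=0$. Let $X:=\sum_xi(a_x-a_x^*)$. We first prove that
\begin{equation}\label{LYgap}
\gap(K-hX)\ge2h\qquad\text{for all }h>0,
\end{equation}
compare \cite{RT,BGLW}. Approximate $Z_t(\zeta):=\Tr\e^{t(\zeta X-K)}$ by $n$-step Trotter products, using the second operator in \eqref{onesite} with $u=i\zeta t/n$. The approximants are stable in $u$ and not identically zero. By Hurwitz's theorem, $Z_t(\zeta)\ne0$ for $\re\zeta>0$.

Let $r_1(\zeta)\ge r_2(\zeta)$ be the two largest real parts of the eigenvalues of $\zeta X-K$. On the right half-plane, the analytic functions $Z_t^{1/t}$ are locally bounded and free of zeros. They converge to a nonzero limit on the positive axis as $t\to\infty$. By the theorems of Vitali and Hurwitz, $r_1=\limsup_tt^{-1}\ln|Z_t|$ is harmonic there. The sum $r_1+r_2$ is the logarithm of the spectral radius of the second exterior power of $\e^{\zeta X-K}$, and so it is subharmonic \cite{Ves}.

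Thus $r_1-r_2-2\re\zeta$ is superharmonic. It is continuous, and it is nonnegative on the imaginary axis. It is also at least $-2\|K\|$, because $\zeta X$ is normal and the top eigenvalues of $X$ are $V$, which is simple, and $V-2$. The minimum principle for the half-plane gives \eqref{LYgap}.

Now take $h:=G/(4V^2)$. The operator $X$ has no matrix elements within the sector $\N=N$. So the second eigenvalue of $K-hX$ is at most the gap in this sector. On the other sectors $K\ge G/2$, and hence
\[
\min(K-hX)\ge-\frac{h^2V^2}{G/2-hV}\ge-h .
\]
Together with \eqref{LYgap}, this shows that the gap in the sector is at least $h$.

(b) Let $e:=\eta/(10V^2)$. If the sector $N$ contains an eigenvalue within $e$ of the minimum, then $\mu_N\le E+e$ and $\mu_{N+1}\ge E-e$, whenever these numbers are defined. So there is only one such sector in the first case, and there are at most two adjacent ones in the second. The sectors $N=0$ and $N=V$ are one-dimensional. Any other such sector has $\mu_{N+1}-\mu_N\ge\eta-e$, and by (a) its gap exceeds $e$.
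\end{proof}

The next lemma is the key step. It says that two consecutive addition energies repel each other if the low-energy states differ only in a small region.

\begin{lemma}[Level repulsion]\label{lem:repulsion}
Let $R\subset\Lambda$ be boxes with $|R|\ge2$, let all $|\omega_x|\le1$, and let $1\le N<V$ and $0<e_0\le1$. Let $K$ be $H_\Lambda-\mu_N\N$, shifted so that $\min K=0$, and let $\Pi$ be its spectral projection for $[0,e_0]$. Suppose that for every Hermitian $T$ supported outside $R$, with $\|T\|\le1$, there is $t\in\mathbb R$ with $\|\Pi(T-t)\Pi\|\le1/(10V)$. Then
\[
\mu_{N+1}-\mu_N\ge e_0\Theta^{-C},\qquad\text{where }\Theta:=(2V/\lambda)^{|R|^2}\text{ and }C=C(d,\Delta).
\]
\end{lemma}
\begin{proof}
We write $\cO(s)$ for a quantity bounded by $\Theta^Cs$. Put $G:=\mu_{N+1}-\mu_N$, and assume without loss that $G\le e_0/2$. Write $\chi_-,\chi_0,\chi_+$ for $\psi_{N-1},\psi_N,\psi_{N+1}$. These are eigenvectors of $K$ with eigenvalues $0,0,G$.

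\emph{Step 1: lower bounds from positivity.} Let $\chi$ be one of the three vectors. If $S$ and $S'$ differ by one hop, the eigenvalue equation gives $\chi(S')\le(CV/\lambda)\chi(S)$. A \emph{fibre} is a set of configurations with a given particle number and a given part outside $R$. Any two configurations in a fibre are joined by at most $|R|^2$ hops inside $R$. So each $\chi(S)^2$ is at least $\Theta^{-C}$ times the total $\chi^2$-weight of its fibre.

By hypothesis, the laws of the configuration outside $R$ in any two states in the range of $\Pi$ have $\ell^1$-distance at most $1/5$. Summing over the outside configurations, we obtain for distinct $x,x'\in R$
\begin{equation}\label{amplitudes}
\langle\chi_0,a_x\chi_+\rangle,\quad\langle\chi_-,a_x\chi_0\rangle,\quad\langle\chi_-,a_xa_{x'}\chi_+\rangle\ \ge\ \Theta^{-C}.
\end{equation}

Next let $f\chi$ be a real normalized first excited state in the sector of $\chi$, with excitation energy $\gamma'\le e_0/2$. Let $\bar f$ and $m$ be the conditional means of $f$ and $f^2$ under the law $\chi^2$, given the configuration outside $R$. Denote the mean under $\chi^2$ by $\mathsf E$. The hypothesis gives $\mathsf E|m-1|\le1/5$. Applied to $T=\sgn\bar f$, it also gives $\mathsf E|\bar f|\le1/10$. Hence $\mathsf E(m-\bar f^2)^{1/2}\ge7/10$. Summing over unordered pairs which differ by one hop, we get
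\[
\gamma'=\lambda\sum_{S\sim S'}\chi(S)\chi(S')\big(f(S)-f(S')\big)^2\ge\Theta^{-C}\,\mathsf E(m-\bar f^2)\ge\tfrac14\Theta^{-C}.
\]
So there is $\gamma$ with $e_0\Theta^{-C}\le\gamma\le1$ which is a lower bound for the gap in each of the three sectors.

\emph{Step 2: a polynomial with an approximate double zero.} Suppose that $G\le\theta^2\gamma$, where $\theta=\Theta^{-C'}$ and $C'$ is a large constant. It suffices to derive a contradiction. Put $\beta:=1/(\theta\gamma)$ and $a:=\sum_xa_x$, and define
\[
\Phi_T(u,v):=\langle\chi_-,\e^{-\beta K+ua}\,T\,\e^{-\beta K+va}\chi_+\rangle,\qquad\tau(T):=\Phi_T(-1,1).
\]
By \eqref{onesite}, Lemma~\ref{lem:convex} and the Trotter formula, $\Phi_T$ is a stable polynomial whenever $T$ is admissible.

We expand the exponentials in Dyson series, in which each factor $a$ removes one particle. If $T$ changes the particle number by at most three, $\Phi_T$ has degree at most five and coefficients $\cO(\|T\|)$. If $T$ conserves the particle number, only the three sectors occur. In each of them, $\e^{-s\beta K}$ with $0\le s\le1$ differs from the projection onto $\chi$ by at most $\theta+\e^{-s/\theta}$. Integrating over the insertion times gives, coefficient by coefficient,
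\begin{equation}\label{quadratic}
\Phi_T(u,v)=c\,(t_+u^2+2t_0uv+t_-v^2)+\cO(\theta\|T\|).
\end{equation}
Here $t_i:=\langle\chi_i,T\chi_i\rangle$, and $c:=\frac12\langle\chi_-,a\chi_0\rangle\langle\chi_0,a\chi_+\rangle\ge\Theta^{-C}$ by \eqref{amplitudes}. In particular, $\Phi_1=c(u+v)^2+\cO(\theta)$ and $\tau(K)=\cO(\theta)$.

\emph{Step 3: $\tau$ is small on one-site operators and on the hopping.} Let $F$ be a real operator on at most two sites, with $\|F\|\le3$, such that $\e^{sF}$ is admissible for $s\ge0$. Take $s=\theta^{1/2}$. The polynomial $p(t):=\Phi_{\e^{sF}}(t-1,t+1)$ is real-rooted, so $p'(0)^2\ge p(0)p''(0)$. We have
\[
p(0)=s\tau(F)+\cO(\theta),\qquad p'(0)=\cO(s),\qquad p''(0)=8c+\cO(s).
\]
It follows that $\tau(F)\le\cO(\theta^{1/2})$. For a real one-site operator $F$ this applies to both $F$ and $-F$, so $\tau(F)=\cO(\theta^{1/2})$.

By Lemma~\ref{lem:convex}, the upper bound also applies to $F^\pm_{xy}:=a_x^*a_y+a_y^*a_x\pm2n_xn_y$. Now
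\[
-h_{xy}=\lambda\,\frac{1-\Delta}2F^+_{xy}+\lambda\,\frac{1+\Delta}2F^-_{xy},
\]
and both coefficients are positive. Since $\tau(K)=\cO(\theta)$, each $\tau(F^\pm_{xy})$ is therefore $\cO(\theta^{1/2})$ in absolute value. Thus, for every edge,
\begin{equation}\label{hopsmall}
\tau(a_x^*a_y)+\tau(a_y^*a_x)=\cO(\theta^{1/2}).
\end{equation}

\emph{Step 4: a quadratic inequality.} Let $F=F_1+F_2$, where $F_1$ and $F_2$ are real one-site operators of norm at most one at sites different from $x$. Put $T:=\e^{sF_1}\e^{sF_2}$ with $s=\theta^{1/4}$. Multiply $T$ by the third operator in \eqref{onesite} and apply $\tau$. The result is a real stable polynomial in $(\alpha,\alpha')$, so
\[
\tau(Tn_x)\,\tau\big(T(1-n_x)\big)\ge\tau(Ta_x)\,\tau(Ta_x^*).
\]
By Step 3, $\tau(T)=\cO(s^2)$, and $\tau(TF_x)=s\tau(FF_x)+\cO(s^2)$ for $F_x\in\{n_x,a_x,a_x^*\}$. Dividing by $s^2$, we obtain
\begin{equation}\label{cone}
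\tau(Fa_x)\,\tau(Fa_x^*)+\tau(Fn_x)^2\le\cO(\theta^{1/4}).
\end{equation}

\emph{Step 5: the contradiction.} The differences $\rho_y:=\langle\chi_+,n_y\chi_+\rangle-\langle\chi_-,n_y\chi_-\rangle$ add up to $2$. By hypothesis, the sites outside $R$ contribute at most $1/5$. So there is $x\in R$ with $\rho_x\ge1/V$. Let $x'\in R$ be a neighbour of $x$. By \eqref{amplitudes},
\[
\phi:=\tau(a_xa_{x'})=\e^{-\beta G}\langle\chi_-,a_xa_{x'}\chi_+\rangle\ge\Theta^{-C}.
\]
Taking $F=a_{x'}$ in \eqref{cone} gives $\tau(a_{x'}a_x^*)\le\cO(\theta^{1/4})$. The same holds with $x$ and $x'$ exchanged. By \eqref{hopsmall}, both quantities are $\cO(\theta^{1/4})$ in absolute value. Then \eqref{cone} also gives $\tau(a_{x'}n_x)=\cO(\theta^{1/8})$.

For $y\ne x$ take $F=a_{x'}+rn_y$. Choose $|r|=\Theta^{-C}$ so small that $\tau(Fa_x)\ge\phi/2$, and choose the sign of $r$ so that $r\tau(n_ya_x^*)\ge0$. The first product in \eqref{cone} is then at least $-\cO(\theta^{1/4})$. Hence $\tau(Fn_x)=\cO(\theta^{1/8})$, and therefore $\tau(n_yn_x)=\cO(\theta^{1/8})$.

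We sum over $y$ and use $n_x^2=n_x$ and Step 3. This yields $\tau(n_x(\N-N))=\cO(\theta^{1/8})$. On the other hand, \eqref{quadratic} gives
\[
\tau\big(n_x(\N-N)\big)=c\rho_x+\cO(\theta)\ge\Theta^{-C}-\cO(\theta).
\]
The two estimates are incompatible if $C'$ is large.
\end{proof}

For the last lemma we need a simple bound. Let $\Psi$ be a normalized ground state of $K=H_\Lambda-E\N$, for an arbitrary real potential. Then $\langle\Psi,T^*[K,T]\Psi\rangle\ge0$ for every operator $T$. Taking $T=a_x$ or $T=a_x^*$ and using $\|h_{xy}\|\le2\lambda$, we get
\begin{equation}\label{occupation}
\big|\langle\Psi,n_x\Psi\rangle-1_{\omega_x<E}\big|\le\frac{8d\lambda}{|\omega_x-E|}.
\end{equation}

\begin{lemma}\label{lem:density}
Let $F$ be a measurable function of $(\omega_x)_{x\in\Lambda}$, with $|F|\le1$, which does not change when the same constant is added to all $\omega_x$. Then the signed measure $I\mapsto\E[F1_{\mu_N\in I}]$ has a density which is bounded by $CV$ on $\mathbb R$ and Lipschitz on $J$ with constant $CV^2$. If $F$ is the indicator of an event $\mathcal A$, the density is at most $CV\,\PP(\mathcal A)^{1/2}$ on $J$. Here $C=C(g,J)$.
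\end{lemma}
\begin{proof}
Decompose $\mathbb R^\Lambda$ into lines parallel to $(1,\dots,1)$. On each line, $F$ is constant and $\mu_N$ increases at unit speed. The density at $E$ is thus an integral over the lines of $F\prod_xg(\omega_x)$, evaluated at the point where $\mu_N=E$. Its variation on an interval $I$ is consequently at most
\begin{equation}\label{variation}
\sum_{x\in\Lambda}\int1_{\mu_N\in I}\ |dg|(\omega_x)\prod_{y\ne x}g(\omega_y)\,d\omega_y .
\end{equation}
With $I=\mathbb R$ this gives the bound $CV$. That bound remains valid if one factor $g$ is replaced by the uniform density on $[-1,1]$.

Now let $I\subset J$. The measure $|dg|$ is at most a multiple of the Lebesgue measure on $[-1,1]$ plus atoms at the discontinuities of $g$. By the bound just proved, the first part contributes at most $CV|I|$ for each $x$.

For an atom, fix $\omega_x$ at the discontinuity and shift all other variables together. By the Hellmann--Feynman formula, $\mu_N$ then moves at speed $1-p_N(x)$, with $p_N(x)$ as in the proof of Proposition~\ref{prop:kappa}. Both $\psi_{N-1}$ and $\psi_N$ are ground states of $H_\Lambda-\mu_N\N$. While $\mu_N\in J$, \eqref{occupation} and Assumptions~\ref{ass}(iii) therefore give $|p_N(x)|\le1/2$. So each line meets $\{\mu_N\in I\}$ in an interval of length at most $2|I|$. The supremum of $\prod_{y\ne x}g(\omega_y)$ along a line is at most its variation, whose integral over the lines is at most $CV$. Hence the atom also contributes at most $CV|I|$, and \eqref{variation} is at most $CV^2|I|$.

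Finally, a nonnegative function on $J$ with Lipschitz constant $CV^2$ and integral at most $\PP(\mathcal A)$ is bounded by $CV\,\PP(\mathcal A)^{1/2}$.
\end{proof}

\end{document}
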